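\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[textwidth=15cm,textheight=24cm,hmarginratio=1:1,vmarginratio=1:1]{geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathcal M}
\newcommand{\F}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\bU}{\mathbf U}
\newcommand{\bV}{\mathbf V}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Primarity of the disc algebra]{Primarity of the disc algebra, the ball and polydisc algebras, and $L^1/H^1_0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the disc algebra is a primary Banach space. The same holds for the algebra $A(\Omega)$ of every bounded symmetric domain, in particular for the ball and polydisc algebras, and for $L^1/H^1_0$. More precisely, for every operator $T$ on one of these spaces, the identity factors through $T$ or $I-T$ with any constant larger than $2$. Moreover, we determine which operators on these spaces are commutators.
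\end{abstract}

\maketitle

\section{Introduction}

A Banach space $X$ is \textit{primary} if, in every decomposition $X=Y\oplus Z$ into closed subspaces, $Y$ or $Z$ is isomorphic to $X$. The identity of $X$ is said to \textit{factor through} an operator $T\colon X\to X$ \textit{with constant} $C$ if $VTU=I$ for some operators $U,V$ on $X$ with $\|U\|\|V\|\le C$. The space $C[0,1]$ is primary by a theorem of Lindenstrauss and Pe\l czy\'nski \cite{LP}, and so is $L^p$, $1\le p<\infty$, by a theorem of Enflo \cite{Mau,ES}. See \cite{LMMS} and its references for later developments.

The corresponding question for the disc algebra and its relatives dates from the 1970s; see Casazza's problem \cite{Cas}. Bourgain \cite{Bou} proved that $H^\infty$ is primary, and M\"uller \cite{Mul} did so for $H^1$ and $BMO$. Bourgain's proof rests on a representation of $H^\infty$ as an $\ell^\infty$-sum of finite-dimensional spaces. The disc algebra is not a $c_0$-sum of such spaces, because its dual is not separable, and we know of no earlier answer for it.

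Here we answer the question in one and in several variables. Let $\Omega\subset\C^n$ be a bounded symmetric domain, always taken in its standard realization as a convex circular domain. The main examples are the unit disc $\D$, the unit ball and the polydisc. Let $A(\Omega)$ be the space of continuous functions on $\overline\Omega$ which are holomorphic in $\Omega$, with the supremum norm.

\begin{theorem}\label{t1}
Let $T$ be an operator on $A(\Omega)$ and $C>2$. Then the identity factors through $T$ or $I-T$ with constant $C$. Moreover, $A(\Omega)$ is primary.
\end{theorem}

The method has a parallel in the work of Miihkinen, Pau, Per\"al\"a and Wang \cite{MPPW} on the rigidity of Volterra-type operators on the ball, which extends \cite{MNST}. They use that a finite measure attached to the operator has negligible mass near almost every boundary point, and make this uniform on a large set by Egorov's theorem \cite[Lemma 4.1]{MPPW}. A gliding hump along nested sets then produces a copy of $\ell^p$ fixed by the operator. We apply two analogous steps to an arbitrary operator $T$, using the measure which represents $f\mapsto Tf(x)$, with its atom at $x$ removed. For $A(\Omega)$, Baire's theorem takes the place of Egorov's. The main additional point is that each hump must carry a complemented copy of the whole space, instead of a single test function. The study of operators on $L^1$ and $C(K)$ through the atoms of their representing measures goes back to Kalton \cite{Kal} and Weis \cite{Wei}.

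Our second result concerns the predual of $H^\infty(\D)$. Here the good set is only a set of positive measure, and we reach it by composing with a suitable inner function.

\begin{theorem}\label{t2}
Let $T$ be an operator on $L^1/H^1_0$ and $C>2$. Then the identity factors through $T$ or $I-T$ with constant $C$. Moreover, $L^1/H^1_0$ is primary.
\end{theorem}

Let $\LL(X)$ be the algebra of operators on $X$, and let $\M_X$ be the set of operators through which the identity does not factor. A \textit{commutator} is an operator of the form $S_1S_2-S_2S_1$. Brown and Pearcy \cite{BP} described the commutators on Hilbert space. Dosev and Johnson \cite{DJ} conjectured that the same description, with the largest proper ideal in place of the compact operators, is valid whenever such an ideal exists and $X$ is isomorphic to its $c_0$-sum or to one of its $\ell^p$-sums. This is known for $c_0$, $\ell^p$ and $L^p$; see \cite{Apo,Dos,DJ,DJS}. We confirm it for the spaces above.

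\begin{theorem}\label{t3}
Let $X=A(\Omega)$ or $X=L^1/H^1_0$. Then $\M_X$ is the largest proper ideal of $\LL(X)$. An operator on $X$ fails to be a commutator if and only if it has the form $\lambda I+S$ with $\lambda\ne0$ and $S\in\M_X$.
\end{theorem}

All spaces are complex, and all operators are bounded and linear. A contraction is an operator of norm at most one. For a function $f$, the symbol $\|f\|$ denotes the supremum norm. We write $c_0(X)$, $\ell^1(X)$ and $\ell^\infty(X)$ for the usual spaces of $X$-valued sequences, indexed by $k\ge1$.

Section \ref{s2} collects some general facts and introduces the test functions. Theorems \ref{t1}, \ref{t2} and \ref{t3} are proved in Sections \ref{s3}, \ref{s4} and \ref{s5}, respectively.

\section{Preliminaries}\label{s2}

We use Pe\l czy\'nski's \textit{decomposition method} in the following form \cite[Theorem 2.2.3]{AK}. If each of $X$ and $Y$ is isomorphic to a complemented subspace of the other, and $X$ is isomorphic to $c_0(X)$ or to $\ell^1(X)$, then $X$ and $Y$ are isomorphic. The next lemma is the standard way of applying it.

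\begin{lemma}\label{reduce}
Suppose that for every $T\in\LL(X)$ and $\varepsilon>0$ there are $a\in\C$ and contractions $U,V$ on $X$ with
\[
\|VU-I\|<\varepsilon,\qquad \|VTU-aI\|<\varepsilon.
\]
Then for every $T$ and $C>2$ the identity factors through $T$ or $I-T$ with constant $C$, and $\M_X$ is the largest proper ideal of $\LL(X)$. If $X$ is also isomorphic to $c_0(X)$ or to $\ell^1(X)$, then $X$ is primary.
\end{lemma}

\begin{proof}
Let $\varepsilon<1/4$. We have $\|V(I-T)U-(1-a)I\|<2\varepsilon$, and one of $|a|$, $|1-a|$ is at least $1/2$. Hence $VTU$ or $V(I-T)U$ has an inverse of norm at most $(1/2-2\varepsilon)^{-1}$. This gives the first claim.

The set $\M_X$ is stable under left and right multiplication by operators. It contains every proper ideal and does not contain $I$. If $V(S_1+S_2)U=I$, then the first claim, applied to $VS_1U$, shows that the identity factors through $S_1$ or $S_2$. So $\M_X$ is closed under addition.

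Finally, let $P$ be a projection. Replacing it by $I-P$ if necessary, we have $VPU=I$ for some $U,V$. Then $PUV$ is a projection onto a subspace of $PX$ isomorphic to $X$. By the decomposition method, $PX$ is isomorphic to $X$.
\end{proof}

Write $A=A(\Omega)$. Let $\Sigma$ be the Shilov boundary of $\Omega$, so that $\|f\|=\max_\Sigma|f|$ for $f\in A$, and let $G$ be the compact group of linear automorphisms of $\Omega$. We need the following facts \cite{Loos,Kau}.
\begin{enumerate}
\item[(a)] The group $G$ acts transitively on $\Sigma$. There is a $G$-invariant inner product $\langle\cdot,\cdot\rangle$ on $\C^n$ whose norm satisfies $|z|\le1$ on $\overline\Omega$ and $|z|=1$ on $\Sigma$.
\item[(b)] For $w\in\Omega$, the map
\[
\varphi_w(z)=w+B(w,w)^{1/2}(I+z\,\square\,w)^{-1}z
\]
is an automorphism of $\Omega$ and a homeomorphism of $\overline\Omega$, and it maps $\Sigma$ onto $\Sigma$. Here the matrix $z\,\square\,w$ is linear in $z$ and conjugate linear in $w$, and $I+z\,\square\,w$ is invertible for $z\in\overline\Omega$ and $w\in\Omega$. The Bergman operator $B(w,w)$ is positive, and it tends to $0$ as $w$ tends to a point of $\Sigma$.
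\end{enumerate}
For the ball and the polydisc, $\Sigma$ is the sphere and the torus, respectively, and the $\varphi_w$ are the usual M\"obius maps. Since $\Sigma$ is invariant under multiplication by unimodular scalars, it has no isolated points.

For $x\in\Sigma$ put $p_x(z)=(1+\langle z,x\rangle)/2$. Then $\|p_x\|=p_x(x)=1$ and
\begin{equation}\label{peak}
|p_x(y)|^2\le 1-|y-x|^2/4,\qquad y\in\Sigma .
\end{equation}
We need one more family of test functions. In the ball they can be taken to be small positive powers of $p_e$.

\begin{lemma}\label{test}
Let $e\in\Sigma$ and $\kappa>0$. There is $u\in A$ with $\|u\|\le1$ and $u(0)>1-\kappa$ such that $\varphi_{te}\to e$ as $t\to1^-$, uniformly on compact subsets of $\{z\in\overline\Omega:u(z)\ne0\}$.
\end{lemma}

\begin{proof}
The polynomial $h(z)=\det(I+z\,\square\,e)$ satisfies $h(0)=1$. By (b), $h(tz)\ne0$ for $z\in\overline\Omega$ and $0\le t<1$. Thus $\Lambda=\{z\in\overline\Omega:h(z)\neq0\}$ contains $\Omega$ and is star-shaped, and $h$ has a continuous logarithm on $\Lambda$ which vanishes at $0$. For $s>0$ let $u=(h/\|h\|)^s$ on $\Lambda$ and $u=0$ on $\overline\Omega\setminus\Lambda$. Then $u\in A$, $\|u\|=1$, and $u(0)=\|h\|^{-s}>1-\kappa$ if $s$ is small.

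The matrices $(I+t\,z\,\square\,e)^{-1}$ are uniformly bounded for $0\le t\le1$ and $z$ in a compact subset of $\Lambda$. Since $B(te,te)\to0$, the formula in (b) gives the convergence.
\end{proof}

\section{Primarity of $A(\Omega)$}\label{s3}

We first show that every operator acts almost as a scalar on some open part of the boundary. This is our counterpart of \cite[Lemma 4.1]{MPPW}. Open subsets of $\Sigma$ are understood in the relative topology.

\begin{lemma}\label{local}
Let $T\in\LL(A)$, $\varepsilon>0$, and let $O\subset\Sigma$ be open and non-empty. There are a non-empty open set $W\subset O$, a number $\delta>0$ and $a\in\C$ such that
\[
|Tf-af|\le\varepsilon\quad\text{on }W
\]
for every $f\in A$ with $\|f\|\le1$ and $|f|\le\delta$ on $\Sigma\setminus W$.
\end{lemma}

\begin{proof}
For $x\in\Sigma$ and $r>0$, let $\F_r(x)$ be the set of all $f\in A$ such that
\[
\|f\|\le1,\qquad f(x)=0,\qquad |f(y)|\le r\ \text{ for } y\in\Sigma,\ |y-x|\ge r .
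\]
Put $N_r(x)=\sup\{|Tf(x)|:f\in\F_r(x)\}$. The functional $f\mapsto Tf(x)$ is represented by a measure $\mu_x$ on $\Sigma$ with $\|\mu_x\|\le\|T\|$. Hence, for every $x$,
\begin{equation}\label{vanish}
N_r(x)\le|\mu_x|\big(\{y:0<|y-x|<r\}\big)+r\|T\|\longrightarrow0\qquad\text{as }r\to0 .
\end{equation}

Fix $e\in\Sigma$. For $\gamma\in G$ we have
\[
N_r(\gamma e)=\sup_{f\in\F_r(e)}|T(f\circ\gamma^{-1})(\gamma e)|,
\]
which is a supremum of continuous functions of $\gamma$. So $\{\gamma:N_r(\gamma e)\le\varepsilon/4\}$ is compact. By transitivity, its image under $\gamma\mapsto\gamma e$ is the set $\{x\in\Sigma:N_r(x)\le\varepsilon/4\}$, which is therefore closed. By \eqref{vanish}, these sets cover $\Sigma$ as $r$ runs through $1,1/2,1/3,\dots$. Baire's theorem gives $r>0$ and a non-empty open set $W_0\subset O$ on which $N_r\le\varepsilon/4$.

By \eqref{peak} there is a positive integer $s$ such that $|p_x(y)|^s\le r$ whenever $x,y\in\Sigma$ and $|y-x|\ge r$. The function $a(x)=T(p_x^s)(x)$ is continuous. Choose $a\in\C$ and a non-empty open set $W\subset W_0$, of diameter less than $r$, on which $|a(x)-a|\le\varepsilon/2$. Put $\delta=r$.

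If $f$ is as in the statement and $x\in W$, then $\frac12(f-f(x)p_x^s)\in\F_r(x)$. Therefore $|Tf(x)-a(x)f(x)|\le\varepsilon/2$, and the lemma follows.
\end{proof}

Next we place a copy of the whole algebra under a prescribed hump.

\begin{prop}\label{copy}
Let $\psi\in A$ with $\|\psi\|=1$, and let $0<\eta<1$. There are contractions $U,V$ on $A$ such that, for all $f,g\in A$,
\begin{equation}\label{UV}
\|VU-I\|\le\eta,\qquad |Uf|\le\|f\|\,|\psi|,\qquad \|Vg\|\le\|\psi g\| .
\end{equation}
\end{prop}

\begin{proof}
Let $\kappa=\eta/7$. After multiplying $\psi$ by a unimodular constant, we may assume that the open set $W=\{x\in\Sigma:|\psi(x)^2-1|<\kappa\}$ is not empty. Fix $e\in\Sigma$ and take $u$ from Lemma \ref{test}. For an integer $N$ put $\omega=\exp(2\pi i/N)$ and $u_j(z)=u(\omega^jz)$. By uniform continuity and the mean value property, $N^{-1}\sum_{j=1}^Nu_j^2$ tends uniformly to $u(0)^2$ as $N\to\infty$. Fix $N$ with
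\begin{equation}\label{mean}
\Big\|\frac1N\sum_{j=1}^Nu_j^2-1\Big\|\le3\kappa .
\end{equation}

Choose disjoint non-empty open sets $W_1,\dots,W_N\subset W$, and $\gamma_j\in G$ with $\gamma_je\in W_j$. By Lemma \ref{test}, if $t$ is close to $1$, then the automorphisms $\tau_j(z)=\gamma_j\varphi_{te}(\omega^jz)$ satisfy
\begin{equation}\label{into}
\tau_j(z)\in W_j\quad\text{whenever } z\in\Sigma\text{ and }|u_j(z)|\ge\kappa/N .
\end{equation}
Define
\[
U_0f=\sum_{j=1}^N(u_jf)\circ\tau_j^{-1},\qquad V_0g=\frac1N\sum_{j=1}^Nu_j\cdot(g\circ\tau_j).
\]
Clearly $\|V_0\|\le1$. Let $\|f\|\le1$. By \eqref{into}, the $j$th term of $U_0f$ has modulus at most $\kappa/N$ on $\Sigma\setminus W_j$. Hence $\|U_0f\|\le1+\kappa$, and $|U_0f|\le\kappa$ on $\Sigma\setminus W$. It follows that
\begin{equation}\label{mult}
\|(\psi^2-1)U_0f\|\le2\kappa .
\end{equation}

For $i\ne j$ we have
\[
\big\|u_j\cdot\big((u_if)\circ\tau_i^{-1}\circ\tau_j\big)\big\|\le\kappa/N .
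\]
Indeed, at a point $z\in\Sigma$ either $|u_j(z)|<\kappa/N$, or $\tau_j(z)$ lies in $W_j$ and thus outside $W_i$. So the off-diagonal terms of $V_0U_0f$ contribute at most $\kappa$, and \eqref{mean} gives $\|V_0U_0-I\|\le4\kappa$.

Put $Uf=(1+\kappa)^{-1}\psi\,U_0f$ and $Vg=V_0(\psi g)$. These are contractions which satisfy the last two estimates in \eqref{UV}. By \eqref{mult}, $\|(1+\kappa)VU-I\|\le6\kappa$, and so $\|VU-I\|\le7\kappa=\eta$.
\end{proof}

We now let the humps glide. Properties (i) and (ii) below will be needed only in Section \ref{s5}.

\begin{prop}\label{glide}
Let $O_1\supset O_2\supset\cdots$ be open neighbourhoods in $\Sigma$ of a point $e$, with diameters tending to zero, and let $r_k>0$. There are operators $\bU\colon c_0(A)\to A$ and $\bV\colon A\to c_0(A)$ such that $\bV\bU=I$, $\|\bU\|\le2$, and for every $k$
\begin{enumerate}
\item[(i)] $|\bU f|\le r_k\|f\|$ on $\Sigma\setminus O_k$, if $f=(f_j)$ and $f_j=0$ for $j<k$;
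\item[(ii)] $\|(\bV g)_k\|\le2\sup_{O_k}|g|+2^{-k}\|g\|$ for $g\in A$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\delta_k=16^{-k}\min\{1,r_1,\dots,r_k\}$. We construct $\psi_k\in A$ with $\psi_k(e)=0$ and
\begin{equation}\label{humps}
\|\psi_k\|=1,\qquad |\psi_k|\le\delta_k\ \text{ on }\Sigma\setminus O_k,\qquad \|\psi_i\psi_k\|\le16^{-k}\ \text{ for }i<k .
\end{equation}
Given $\psi_1,\dots,\psi_{k-1}$, the set $O_k'=\{x\in O_k:|\psi_i(x)|<16^{-k}\text{ for }i<k\}$ is a neighbourhood of $e$. Pick $x\in O'_k\setminus\{e\}$. The functions $(1-p_e)p_x^s$ have norm at least $|1-p_e(x)|>0$, and they tend to zero uniformly on $\Sigma\setminus O'_k$ as the integer $s$ tends to infinity. Normalizing one of them, we get $\psi_k$ with $|\psi_k|\le\delta_k$ on $\Sigma\setminus O_k'$. This gives \eqref{humps}.

Consider finitely many of the numbers $|\psi_k(x)|$ at a given point, and let $|\psi_i(x)|$ be the largest. The others satisfy $|\psi_k(x)|^2\le\|\psi_i\psi_k\|\le16^{-k}$. Hence
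\begin{equation}\label{sum}
\sum_k|\psi_k|\le2 .
\end{equation}

Let $U_k,V_k$ be given by Proposition \ref{copy} for $\psi_k$ and $\eta=16^{-k}$, and put
\[
\bU f=\sum_kU_kf_k,\qquad \bV_0g=\big(V_k(g-g(e))\big)_k .
\]
By \eqref{UV} and \eqref{sum}, the series converges in $A$ and $\|\bU\|\le2$. Property (i) follows from $\sum_{j\ge k}\delta_j\le r_k$. Also $\|\bV_0\|\le2$ and
\begin{equation}\label{V0}
\|(\bV_0g)_k\|\le\sup_{O_k}|g-g(e)|+2\delta_k\|g\| .
\end{equation}
Since $g$ is continuous at $e$, this shows that $\bV_0g\in c_0(A)$.

Let $E=I-\bV_0\bU$. As $(\bU f)(e)=0$, the estimates \eqref{UV} and \eqref{humps} give
\[
\|(Ef)_k\|\le\Big(16^{-k}+\sum_{i\ne k}\|\psi_i\psi_k\|\Big)\|f\|\le(k+1)16^{-k}\|f\|\le8^{-k}\|f\| .
\]
Thus $\bV=(I-E)^{-1}\bV_0$ is well defined, $\|\bV\|\le3$ and $\bV\bU=I$. Finally $\bV=\bV_0+E\bV$, so (ii) follows from \eqref{V0} and the inequality $2\delta_k+3\cdot8^{-k}\le2^{-k}$.
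\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{t1}}]
By Proposition \ref{glide}, $c_0(A)$ is isomorphic to a complemented subspace of $A$. The decomposition method, applied with $X=c_0(A)$, shows that $A$ is isomorphic to $c_0(A)$. For the disc and the ball, this isomorphism is due to Wojtaszczyk \cite{Wo1,Wo2}.

Let $T\in\LL(A)$ and $\varepsilon>0$, and take $W,\delta,a$ from Lemma \ref{local}. Let $0<\eta<\min\{1,\delta\}$. Choose $\psi=p_x^s$, with $x\in W$ and $s$ so large that $|\psi|\le\eta$ on $\Sigma\setminus W$, and take $U,V$ from Proposition \ref{copy}. If $\|f\|\le1$, then Lemma \ref{local} applies to $Uf$. Hence
\[
\|V(T-aI)Uf\|\le\|\psi\cdot(T-aI)Uf\|\le\varepsilon+\eta(\|T\|+|a|),
\]
and consequently
\begin{equation}\label{scalar}
\|VU-I\|\le\eta,\qquad\|VTU-aI\|\le\varepsilon+\eta(\|T\|+2|a|).
\end{equation}
Since $\varepsilon$, and then $\eta$, may be taken arbitrarily small, Lemma \ref{reduce} completes the proof.
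\end{proof}

\section{Primarity of $L^1/H^1_0$}\label{s4}

Let $m$ be normalized Lebesgue measure on the unit circle $\T$, and let $H^1_0$ consist of the functions in $H^1$ which vanish at the origin. In this section $X=L^1(\T)/H^1_0$. Then $X^*=H^\infty$ under the pairing $\int fg\,dm$, and the adjoints of operators on $X$ are exactly the weak$^*$ continuous operators on $H^\infty$. We carry out the three steps of Section \ref{s3} for these operators. Inequalities between elements of $L^\infty(\T)$ are meant almost everywhere.

\begin{lemma}\label{local2}
Let $S$ be a weak$^*$ continuous operator on $H^\infty$, $\varepsilon>0$, and let $O\subset\T$ have positive measure. There are a set $K\subset O$ of positive measure, a number $\delta>0$ and $a\in\C$ such that
\[
|Sf-af|\le\varepsilon\quad\text{on }K
\]
for every $f\in H^\infty$ with $\|f\|\le1$ and $|f|\le\delta$ on $\T\setminus K$.
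\end{lemma}

\begin{proof}
Choose a Borel representative of $Sf$ for each polynomial $f$ with coefficients in $\mathbb Q+i\mathbb Q$. For $x$ outside one null set, which we discard, the map $f\mapsto Sf(x)$ is $(\mathbb Q+i\mathbb Q)$-linear on these polynomials and satisfies $|Sf(x)|\le\|S\|\|f\|$. It is therefore given by a measure $\mu_x$ on $\T$ with $\|\mu_x\|\le\|S\|$. By uniform approximation, for each $f\in A(\D)$ we have
\[
Sf(x)=\int f\,d\mu_x\quad\text{for almost every }x .
\]
The function $x\mapsto\int f(\bar xy)\,d\mu_x(y)$ is measurable when $f$ is a monomial, and hence for every $f\in A(\D)$.

With $\F_r(x)\subset A(\D)$ as in Lemma \ref{local}, put
\[
N_r(x)=\sup_{f\in\F_r(x)}\Big|\int f\,d\mu_x\Big|=\sup_{f\in\F_r(1)}\Big|\int f(\bar xy)\,d\mu_x(y)\Big| .
\]
This function is measurable, because $\F_r(1)$ is separable. As in \eqref{vanish}, it tends to zero pointwise as $r\to0$. By Egorov's theorem, there is $r>0$ such that $N_r\le\varepsilon/4$ on a subset of $O$ of positive measure.

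Choose $s$ as in Lemma \ref{local} and put $a(x)=\int p_x^s\,d\mu_x$. This function is measurable as well. So there are $a\in\C$ and a compact set $K\subset O$, of positive measure and diameter less than $r/2$, on which $N_r\le\varepsilon/4$ and $|a(x)-a|\le\varepsilon/2$. Put $\delta=r/2$.

Let $f$ be as in the statement, and let $f_\rho(z)=f(\rho z)$. If $\rho<1$ is close to $1$, the Poisson formula gives $|f_\rho(y)|\le r$ for all $y\in\T$ with $\operatorname{dist}(y,K)\ge r/2$. Then $\frac12(f_\rho-f_\rho(x)p_x^s)\in\F_r(x)$ for every $x\in K$, and so $|Sf_\rho-af_\rho|\le\varepsilon$ on $K$. Now $f_\rho\to f$ weak$^*$, and the set $\{g\in H^\infty:|g|\le\varepsilon\text{ on }K\}$ is weak$^*$ closed. The lemma follows.
\end{proof}

The set $K$ may be nowhere dense, so the M\"obius maps of Proposition \ref{copy} are no longer enough. We use instead Marshall's theorem \cite{Mar}: the finite linear combinations of Blaschke products are norm dense in $H^\infty$.

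\begin{prop}\label{copy2}
Let $\psi\in H^\infty$ with $\|\psi\|=1$, and let $0<\eta<1$. There are weak$^*$ continuous contractions $U,V$ on $H^\infty$ which satisfy \eqref{UV}.
\end{prop}

\begin{proof}
Let $\kappa=\eta/3$. Composition with an automorphism of $\D$ is a weak$^*$ continuous isometric automorphism of the algebra $H^\infty$. After conjugating by such a map and multiplying $\psi$ by a unimodular constant, we may assume that $\psi(0)^2>1-\kappa$. Choose a finite combination $F=\sum_jc_jB_j$ of Blaschke products with $\|\psi^2-F\|\le\kappa$, and put $\theta=z\prod_jB_j$.

Since $\theta$ is inner and $\theta(0)=0$, it preserves $m$. So $h\mapsto h\circ\theta$ is an isometry of $L^1(\T)$, and it maps $H^1_0$ into itself. Its adjoint $\mathcal E$, the conditional expectation associated with $\theta$, is determined by
\[
\int(\mathcal Eg)\,h\,dm=\int g\cdot(h\circ\theta)\,dm,\qquad g\in L^\infty,\ h\in L^1 .
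\]
It is a weak$^*$ continuous contraction which maps $H^\infty=(H^1_0)^\perp$ into itself. It also satisfies $\mathcal E(g\cdot(f\circ\theta))=f\,\mathcal Eg$ for bounded $f$ and $g$.

For $k\ge1$, the $k$th Fourier coefficient of $\mathcal EF$ equals
\[
\int F\,\overline{\theta^k}\,dm=\sum_jc_j\int\overline{\theta^k/B_j}\,dm=0,
\]
because $\theta^k/B_j$ belongs to $H^\infty$ and vanishes at $0$. Thus $\mathcal EF$ is the constant $F(0)$, and
\[
\|\mathcal E(\psi^2)-1\|\le\kappa+|F(0)-1|\le3\kappa .
\]

Put $Uf=\psi\cdot(f\circ\theta)$ and $Vg=\mathcal E(\psi g)$. Then $VUf=f\,\mathcal E(\psi^2)$, so \eqref{UV} holds. The operator $V$ is clearly weak$^*$ continuous. So is $U$, since it preserves bounded pointwise convergence of sequences in $\D$ and $X$ is separable.
\end{proof}

\begin{prop}\label{glide2}
Let $K_1\supset K_2\supset\cdots$ be measurable subsets of $\T$ with $0<m(K_{k+1})\le m(K_k)/2$, and let $r_k>0$. There are weak$^*$ continuous operators $\bU\colon\ell^\infty(H^\infty)\to H^\infty$ and $\bV\colon H^\infty\to\ell^\infty(H^\infty)$ such that $\bV\bU=I$, $\|\bU\|\le2$, and for every $k$
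\begin{enumerate}
\item[(i)] $|\bU f|\le r_k\|f\|$ on $\T\setminus K_k$, if $f_j=0$ for $j<k$;
\item[(ii)] $\|(\bV g)_k\|\le\|g\|_{L^\infty(K_k)}+2^{-k}\|g\|$ for $g\in H^\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\delta_k$ be as in Proposition \ref{glide}. Let $\psi_k$ be an outer function whose modulus is
\[
\delta_k\ \text{ on }\T\setminus K_k,\qquad 1\ \text{ on }K_k\setminus K_{k+1},\qquad 16^{-j}\ \text{ on }K_j\setminus K_{j+1}\ \ (j>k).
\]
It exists because $\sum_jj\,m(K_j)<\infty$. These functions satisfy \eqref{humps} with $K_k$ in place of $O_k$, and hence also \eqref{sum}.

Take $U_k,V_k$ from Proposition \ref{copy2} for $\psi_k$ and $\eta=16^{-k}$, and denote their preadjoints by $U_{k*},V_{k*}$. By \eqref{sum}, we have $\sum_k\|U_{k*}x\|\le2\|x\|$ for $x\in X$. So $\bU f=\sum_kU_kf_k$, which converges boundedly almost everywhere, defines the adjoint of the operator $x\mapsto(U_{k*}x)_k$ from $X$ to $\ell^1(X)$. Likewise $\bV_0g=(V_kg)_k$ defines the adjoint of $(x_k)\mapsto\sum_kV_{k*}x_k$. We have $\|\bV_0\|\le1$ and
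\[
\|(\bV_0g)_k\|\le\|g\|_{L^\infty(K_k)}+\delta_k\|g\| .
\]
Exactly as in Proposition \ref{glide}, property (i) holds, and $E=I-\bV_0\bU$ satisfies $\|(Ef)_k\|\le8^{-k}\|f\|$. Hence $\bV=(I-E)^{-1}\bV_0=\bV_0+E\bV$ is a weak$^*$ continuous left inverse of $\bU$ which satisfies (ii).
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{t2}}]
Taking preadjoints in Proposition \ref{glide2}, we see that $\ell^1(X)$ is isomorphic to a complemented subspace of $X$. By the decomposition method, $X$ is isomorphic to $\ell^1(X)$, a fact which is again due to Wojtaszczyk \cite{Wo1}.

Let $T\in\LL(X)$ and $\varepsilon>0$, and apply Lemma \ref{local2} to $S=T^*$. For $0<\eta<\min\{1,\delta\}$, let $\psi$ be an outer function of modulus $1$ on $K$ and $\eta$ elsewhere. Take $U,V$ from Proposition \ref{copy2}. The computation in the proof of Theorem \ref{t1} gives \eqref{scalar} with $T^*$ in place of $T$. We pass to preadjoints and apply Lemma \ref{reduce}.
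\end{proof}

\section{Commutators}\label{s5}

Let $Z=c_0(X)$ or $Z=\ell^1(X)$. Denote the left and right shifts on $Z$ by $L$ and $R$. Then $LR=I$, and $\Pi=I-RL$ is the projection onto the first coordinate. The following lemma is a variant of the shift technique of Apostol \cite{Apo} and Dosev \cite{Dos}.

\begin{lemma}\label{shift}
Suppose that $X$ is isomorphic to $Z$, and let $T\in\LL(X)$. Assume that there are operators $U\colon Z\to X$ and $V\colon X\to Z$ with $VU=I$ and
\[
\sum_{k\ge0}\|L^kVTUR^k\|<\infty .
\]
Then $T$ is a commutator.
\end{lemma}

\begin{proof}
Since $(LV)(UR)=I$, we have $X=\ker(LV)\oplus UR(Z)$. The first summand contains $U\Pi(Z)$, which is a complemented copy of $X$. By the decomposition method there is an isomorphism $\iota\colon X\to\ker(LV)$. Then $Jf=\iota f_1+URLf$ defines an isomorphism of $Z$ onto $X$, with $JR=UR$ and $LJ^{-1}=LV$.

It suffices to show that $D=J^{-1}TJ$ is a commutator. For $k\ge1$ we have $L^kDR^k=L^kVTUR^k$. So $Y=\sum_{k\ge0}L^kDR^k$ converges in norm, and $Y-LYR=D$.

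If $Z=c_0(X)$, then $Q=\sum_{k\ge1}R^{k-1}\Pi YL^k$ converges strongly, because its terms take values in different coordinates and $\|L^kf\|\to0$. We have
\[
R(LY)-(LY)R=D-\Pi Y,\qquad QR-RQ=\Pi Y .
\]
Hence $D=R(LY-Q)-(LY-Q)R$.

If $Z=\ell^1(X)$, then $Q=\sum_{k\ge1}R^kY\Pi L^{k-1}$ converges strongly, because $\sum_k\|\Pi L^{k-1}f\|=\|f\|$. We have
\[
(YR)L-L(YR)=D-Y\Pi,\qquad LQ-QL=Y\Pi .
\]
Hence $D=(YR-Q)L-L(YR-Q)$.
\end{proof}

\begin{prop}\label{ideal}
Let $X=A(\Omega)$ or $X=L^1/H^1_0$. Then every $T\in\M_X$ is a commutator.
\end{prop}

\begin{proof}
Let first $X=A$. The number $a$ in Lemma \ref{local} must satisfy $|a|\le\varepsilon$. Otherwise \eqref{scalar}, with $\eta$ small, would make $VTU$ invertible, contrary to $T\in\M_X$. So the conclusion of that lemma gives $|Tf|\le2\varepsilon$ on $W$.

Applying this repeatedly, we find numbers $r_k>0$ and non-empty open sets $O_k\subset\Sigma$, with $\overline{O_{k+1}}\subset O_k$ and diameters tending to zero, such that
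\begin{equation}\label{small}
|Th|\le2^{-k}\ \text{ on }O_k\qquad\text{whenever }\|h\|\le1\text{ and }|h|\le r_k\text{ on }\Sigma\setminus O_k .
\end{equation}
By compactness the sets $O_k$ have a common point, so Proposition \ref{glide} provides $\bU$ and $\bV$. Let $\|f\|\le1$ and $f_j=0$ for $j<k$, and put $g=T\bU f$. By (i), we may apply \eqref{small} to $h=\frac12\bU f$. Thus $|g|\le2^{1-k}$ on $O_k$, while $\|g\|\le2\|T\|$. Using (ii) for all indices $j\ge k$, we obtain
\begin{equation}\label{tail}
\|L^{k-1}\bV T\bU R^{k-1}\|\le(4+2\|T\|)\,2^{-k} .
\end{equation}
By Lemma \ref{shift}, $T$ is a commutator.

Now let $X=L^1/H^1_0$. For the same reason as above, Lemma \ref{local2} applied to $T^*$ always gives $|a|\le\varepsilon$. Hence there are sets $K_k$ as in Proposition \ref{glide2}, and numbers $r_k>0$, for which \eqref{small} holds with $T^*$ and $K_k$ in place of $T$ and $O_k$. That proposition then yields \eqref{tail} for $T^*$, with the shifts of $\ell^\infty(H^\infty)$. Taking preadjoints reverses the order of the factors and interchanges the two shifts. So Lemma \ref{shift} applies, with $U=\bV_*$ and $V=\bU_*$.
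\end{proof}

What remains is algebraic. Arguments of a similar kind appear in \cite{DJ,DJS}.

\begin{proof}[\textbf{Proof of Theorem \ref{t3}}]
The hypothesis of Lemma \ref{reduce} was verified in Sections \ref{s3} and \ref{s4}. So $\M_X$ is the largest proper ideal. In particular it is closed, and $\LL(X)/\M_X$ is a simple unital Banach algebra. The unit of a Banach algebra is not a commutator \cite{Wie}. Hence $\lambda I+S$ is not a commutator if $\lambda\ne0$ and $S\in\M_X$.

By Proposition \ref{ideal}, it remains to consider an operator $T$ with $T-\lambda I\notin\M_X$ for every $\lambda\in\C$. A non-zero central element of a simple unital algebra is invertible. Since spectra are non-empty, the centre of $\LL(X)/\M_X$ consists of the scalars, and so the class of $T$ is not central.

As $X$ is isomorphic to $X\oplus X$, the algebra $\LL(X)$ is generated by projections. Indeed, a $2\times2$ operator matrix whose only non-zero entry is off the diagonal is a difference of two projections, and such matrices generate all others. Hence there is a projection $P$ with
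\[
TP-PT=(I-P)TP-PT(I-P)\notin\M_X .
\]
Replacing $P$ by $I-P$ if necessary, we find operators $B_1,B_2$ with $B_1(I-P)TPB_2=I$.

Put $B=B_1(I-P)$ and $U=PB_2$, so that $BU=0$ and $BTU=I$. Then $V=BT-BT^2UB$ satisfies
\[
VU=I,\qquad VTU=0 .
\]
After composing $U$ and $V$ with an isomorphism between $Z$ and $X$, Lemma \ref{shift} shows that $T$ is a commutator.
\end{proof}

\begin{remark}
(1) The operator $T=I/2$ shows that no constant $C<2$ is possible in Theorems \ref{t1} and \ref{t2}.

(2) Every strictly singular operator on these spaces lies in $\M_X$, and is therefore a commutator. For the disc algebra, $\M_X$ even contains operators which are bounded below. Indeed, $A(\D)$ contains a copy of $C[0,1]$ but is not isomorphic to a complemented subspace of it \cite{Pel}. So a composition of embeddings $A(\D)\to C[0,1]\to A(\D)$ is such an operator.

(3) Section \ref{s4} uses outer functions and Marshall's theorem. It does not decide whether the predual of $H^\infty(\Omega)$ is primary when $n\ge2$.
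\end{remark}

\end{document}
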